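\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=2.3cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\DeclareMathOperator{\dist}{dist}

\title{\bf Constant-factor integral multiflows on bounded genus graphs\\ without cuts of size three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give the first constant-factor approximation algorithm for the maximum edge-disjoint paths problem in Eulerian planar graphs and in 4-edge-connected planar graphs. The demands are arbitrary and no congestion is allowed. The best previous ratio was $O(\log n)$. The result holds for integral multiflows in every graph of bounded genus, orientable or not, that has no minimal cut of capacity three. For any graph of bounded genus with $\sigma$ vertices of odd degree we obtain the tight bound $O(1+\sqrt{\sigma})$ on the integrality gap. The main new tool splits the graph into several Eulerian subgraphs, each of which preserves all terminal cuts up to a constant factor, and which overlap only in small cuts. It is based on colorings of the dual graph with bounded weak diameter.
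\end{abstract}

\section{Introduction}

The maximum integral multiflow problem asks for as many paths as possible between given pairs of terminals, subject to edge capacities. With unit capacities and demands it is the maximum edge-disjoint paths problem. Its linear programming relaxation has integrality gap $\Omega(\sqrt n)$ already in planar graphs \cite{GVY97}. The example is a part of the hexagonal grid in which any two paths have to cross, and two paths cannot cross at vertices of degree three without sharing an edge.

There are three established ways around this example. The first restricts the demands. Huang, Mari, Mathieu and Vygen \cite{HMMV} obtained a constant factor when the supply and demand edges can be drawn together on a fixed orientable surface. The second allows two paths on each edge, and this gives a constant factor in planar graphs \cite{CKS09,SS11}. The third, going back to Kleinberg and Tardos \cite{KT95}, keeps arbitrary demands and exact capacities but assumes that all degrees are even. Here the best known ratio for planar graphs is $O(\log n)$ \cite{Kle05,KK13}.

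We show that the third way also leads to a constant factor, on every fixed surface. Even degrees are more than we need: cuts of size three are the only obstruction.

\subsection{Our results}

An instance $(G,H,u)$ consists of a \emph{supply graph} $G=(V,E)$, a \emph{demand graph} $H=(V,D)$, both undirected and loopless, and capacities $u:D\,\dot\cup\,E\to\mathbb Z_{>0}$. For $d\in D$ let $\mathcal P_d$ be the set of paths in $G$ that join the ends of $d$, and let $\mathcal P$ be the disjoint union of these sets. A \emph{multiflow} is a feasible solution of
\begin{equation}\label{eq:lp}
\max \sum_{Q\in\mathcal P} f_Q \quad\text{s.t.}\quad
\sum_{Q\ni e} f_Q\le u(e)\ \ (e\in E),\qquad
\sum_{Q\in\mathcal P_d} f_Q\le u(d)\ \ (d\in D),\qquad f\ge 0 .
\end{equation}
We write $\varphi$ for the optimum value and assume $\varphi>0$. We want an integral multiflow of large value.

A \emph{bond} is a minimal nonempty cut. It splits one component of the graph into two connected \emph{sides}. A \emph{3-bond} is a bond of total capacity exactly three. We call $S\subseteq V$ a \emph{defect set} of $G$ if it meets both sides of every 3-bond. The vertices of odd degree (counting edges with their capacities) always form a defect set. If $G$ has no 3-bond, so does the empty set.

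\begin{theorem}\label{thm:main}
For every $g\ge0$ there are a constant $C_g\ge1$ and a polynomial-time algorithm for the following task. Given an instance $(G,H,u)$ in which $G$ has Euler genus at most $g$, and a defect set $S$ of $G$, compute an integral multiflow of value at least
\[
\frac{1}{C_g}\cdot\frac{\varphi^2}{\varphi+|S|}.
\]
The value of this multiflow is also at least $\varphi/\bigl(C_g(1+\sqrt{|S|})\bigr)$.
\end{theorem}

Only the supply graph has to be embedded, and the surface need not be orientable. Both bounds are tight up to the constant, already in the plane (Section~\ref{sec:proof}). The main case is $S=\emptyset$. Recall that a \emph{multicut} is a set of supply and demand edges after whose deletion no remaining demand can be routed.

\begin{corollary}\label{cor:euler}
Let $G$ have Euler genus at most $g$ and no 3-bond; for example, let $G$ be Eulerian or 4-edge-connected. For arbitrary demands one can compute in polynomial time an integral multiflow of value at least $\varphi/C_g$. Moreover, the minimum capacity of a multicut exceeds the maximum value of an integral multiflow by at most a factor depending only on $g$.
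\end{corollary}

In the presence of 3-bonds, a small and prescribed violation of the capacities suffices.

\begin{corollary}\label{cor:tree}
Let $G$ be connected and of Euler genus at most $g$, and let a spanning tree of $G$ be given. One can compute in polynomial time an integral routing of value at least $\varphi/C_g$ that exceeds the capacity of each tree edge by at most one and respects all other capacities.
\end{corollary}

Section~\ref{sec:overview} outlines the algorithm. Our constant $C_g$ is very large even for $g=0$, and we make no attempt to optimize it. We leave open whether Corollary~\ref{cor:euler} holds in every proper minor-closed class.

\subsection{Related work}

{\bf Approximation and hardness.}
In general graphs the LP yields an $O(\sqrt n)$-approximation \cite{CKS06}. With congestion two it yields a polylogarithmic one \cite{CL16}. Without congestion, no polylogarithmic ratio is possible even in subcubic planar graphs, unless NP has quasi-polynomial algorithms \cite{CKN17}. So Corollary~\ref{cor:euler} needs some assumption beyond bounded genus.

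\medskip
{\bf Eulerian planar graphs.}
Kleinberg and Tardos \cite{KT95} obtained a constant factor for grid-like (``densely embedded, nearly Eulerian'') graphs. Kleinberg \cite{Kle05} gave an $O(\log^2 n)$-approximation for all Eulerian planar graphs. Kawarabayashi and Kobayashi \cite{KK13} improved this to $O(\log n)$ and included 4-edge-connected planar graphs. To our knowledge this ratio has not been improved since. These algorithms first decompose the instance into well-linked parts, which already costs a logarithmic factor.

\medskip
{\bf Constant congestion on surfaces.}
Chekuri, Khanna and Shepherd \cite{CKS09} avoided that loss in planar graphs, at the price of congestion four. S\'eguin-Charbonneau and Shepherd \cite{SS11} reduced the congestion to two. For genus $g$, Chekuri, Naves and Shepherd \cite{CNS13} proved a constant integrality gap with congestion three. They expected that congestion two and a polynomial-time algorithm are possible; both follow from Corollary~\ref{cor:tree}. Our treatment of planar graphs uses the theorem of \cite{CKS09} and also its plan: cut out a disc, move the terminals to its boundary, and apply the Okamura--Seymour theorem. What we add is a way to perform these steps in almost disjoint subgraphs.

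\medskip
{\bf Restricted demands.}
Constant factors without congestion are known when $G+H$ is planar \cite{GKS20,HMMSV} or has bounded orientable genus \cite{HMMV}; see \cite{STV,CNPS} for extensions. These results rest on uncrossing the fractional solution. With arbitrary demands, almost all pairs of paths may have to cross.

\medskip
{\bf Tools from coarse geometry.}
Planar graphs, and more generally graphs of bounded genus, have asymptotic dimension at most two \cite{JL22,BBE}. Dvo\v r\'ak and Norin \cite{DN} showed that triangle-free graphs of bounded genus have 2-colorings with bounded weak diameter. We apply both results to the dual graph, in which 3-bonds become triangles.

\section{Preliminaries}\label{sec:prelim}

Graphs may have parallel edges. Constants hidden in $O(\cdot)$ and $\Omega(\cdot)$ depend only on $g$.

\medskip
{\bf Cuts.}
For a vertex set $X$ of a graph $K$, the cut $\delta_K(X)$ is the set of edges with exactly one end in $X$. Every cut is a disjoint union of bonds. A bond \emph{separates} a set $T$ if both of its sides meet $T$. A graph is \emph{even} if all its degrees are even; then all its cuts have even size.

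\begin{fact}\label{fact:defect}
Let $S$ be a defect set of $G$, let $F\subseteq E$, and let $S'$ consist of $S$ and the ends of the edges in $F$. Then $S'$ is a defect set of $G-F$.
\end{fact}

\begin{proof}
Let $Y$ be a side of a 3-bond of $G-F$ that contains no end of an edge in $F$. Then $\delta_G(Y)=\delta_{G-F}(Y)$. No nonempty proper subset of this set is a cut of $G$, since it would also be a cut of $G-F$. So $Y$ is a side of a 3-bond of $G$ and meets $S$.
\end{proof}

{\bf Graphs on surfaces.}
We refer to \cite{MT01} for the following facts. For fixed $g$, an embedding of Euler genus at most $g$ can be found in polynomial time. Let $K$ be connected and cellularly embedded. We identify the edges of $K$ with those of its dual $K^*$. Every cut of $K$ is an even subgraph of $K^*$, and every cut of $K^*$ is an even subgraph of $K$. A contractible simple closed curve bounds a disc, and every contractible cycle of $K^*$ is a bond of $K$.

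If the surface is not the sphere, a shortest non-contractible cycle $\Gamma$ of $K^*$ can be found in polynomial time. Every shorter closed walk is contractible. Consequently $\Gamma$ is \emph{isometric}: the distance in $K^*$ between two of its vertices equals their distance along $\Gamma$.

\medskip
{\bf Weak diameter.}
The \emph{weak diameter} of a vertex set in a graph $J$ is the largest distance, measured in $J$, between two of its vertices.

\begin{theorem}[\cite{BBE}]\label{thm:asdim}
For all $g$ and $s$ there is a $\rho_0$ with the following property. The vertex set of every graph $J$ of Euler genus at most $g$ has a partition $A_1,A_2,A_3$ such that any sequence of vertices in one class, with consecutive distances at most $s$, has weak diameter at most $\rho_0$.
\end{theorem}

The proof in \cite{BBE} is constructive and yields the partition in polynomial time. Of the next theorem we use only the existence statement.

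\begin{theorem}[\cite{DN}]\label{thm:dn}
For every $g$ there is an integer $\ell$ such that every triangle-free graph of Euler genus at most $g$ has a coloring of its vertices with two colors in which each monochromatic connected subgraph has weak diameter at most $\ell$.
\end{theorem}

{\bf Routing in planar graphs.}
In the next two theorems all capacities and demands are one. A family of paths has \emph{congestion} $m$ if every edge lies on at most $m$ of them.

\begin{theorem}[\cite{OS81}]\label{thm:os}
Let $G$ be a plane graph, let the ends of all demands lie on one face, and let $G+H$ be even. If $|\delta_H(X)|\le|\delta_G(X)|$ for all $X\subseteq V$, then all demands can be routed on edge-disjoint paths, in polynomial time.
\end{theorem}

If $G$ is connected, it suffices to check this condition when $\delta_G(X)$ is a bond.

\begin{theorem}[\cite{CKS09}]\label{thm:cks}
Given a multiflow of value $\varphi'$ in a planar supply graph, one can find in polynomial time paths for $\Omega(\varphi')$ distinct demands with congestion $4$.
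\end{theorem}

{\bf Grouping.}
The following lemma is standard; see, e.g., \cite{CKS09}.

\begin{lemma}\label{lem:group}
Let $M$ be a set of demands whose ends lie in one component of a graph. Give both ends of $d\in M$ a weight $z_d\in(0,1]$, and let $1\le\Lambda\le2\sum_d z_d$. In polynomial time one can find
\begin{itemize}
\item a partition of the $2|M|$ ends into \emph{groups}, each of weight between $\Lambda$ and $3\Lambda$;
\item edge-disjoint trees, one for each group and containing that group;
\item a set $M'\subseteq M$ with $|M'|\ge\sum_d z_d/(6\Lambda)$ such that no group contains ends of two different demands of $M'$.
\end{itemize}
\end{lemma}

\begin{proof}
Root a spanning tree of the component and attach each end as an artificial leaf. While the total weight exceeds $3\Lambda$, take a lowest vertex $v$ whose subtree has weight at least $\Lambda$. If $v$ is a leaf, detach it as a group. Otherwise detach child subtrees of $v$ of total weight between $\Lambda$ and $2\Lambda$; together with $v$ they form the tree of a group. What remains at the end is the last group. Choose $M'$ greedily. Each chosen demand excludes demands of total weight at most $6\Lambda$, including itself.
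\end{proof}

\section{Overview}\label{sec:overview}

The algorithm has the following steps, which are described in Sections~\ref{sec:lp} to~\ref{sec:conflicts}.
\begin{enumerate}
\item Solve the LP \eqref{eq:lp} and reduce to unit capacities and demands.
\item Delete $O(\varphi)$ edges to obtain \emph{pieces} that contain $\Omega(\varphi)$ selected demands in total (Lemma~\ref{lem:pieces}). In a \emph{planar} piece the terminals can send flow to one face. In a \emph{wide} piece they can send flow to two distant parts of the surface.
\item In each piece construct six even graphs, each preserving the terminal cuts up to a constant factor (Lemma~\ref{lem:split}). They overlap only in bonds of bounded size that separate terminals or defects.
\item In each planar piece route a constant fraction of the demands. One of the six graphs groups the terminals, one leads the groups to the face, and four are used for Theorem~\ref{thm:os} (Lemma~\ref{lem:planarroute}).
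\item Do the same in a wide piece, with nested closed walks in place of Theorem~\ref{thm:os} (Lemma~\ref{lem:wideroute}).
\item Among the resulting $\Omega(\varphi)$ paths, only $O(\varphi+|S|)$ pairs share an edge (Lemma~\ref{lem:conflicts}). Output a large subfamily without such pairs.
\end{enumerate}
Throughout, $c\ge3$ denotes an integer that depends only on $g$. It is fixed in Section~\ref{sec:split}.

\section{Reducing to unit capacities (Step 1)}\label{sec:lp}

By the edge formulation of \eqref{eq:lp} and flow decomposition, we find an optimal multiflow $f$ whose support has polynomial size $N$. If $\varphi\ge2N$, rounding down every $f_Q$ gives an integral multiflow of value at least $\varphi/2$, and we are done.

Otherwise we lower every capacity larger than $2N+4$ to that value. This keeps $f$ feasible and creates no 3-bond. Then we replace every supply or demand edge $e$ by $u(e)$ parallel unit edges and spread $f$ evenly over them. The instance still has polynomial size, and a 3-bond is now a bond with three edges.

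We may also assume $\varphi\ge80(g+1)c$, because otherwise a single path is good enough.

\section{Cutting the graph into pieces (Step 2)}\label{sec:pieces}

Let $K$ be a connected, cellularly embedded subgraph of $G$, and let $M$ be a set of $k\ge1$ demands with both ends in $K$. Let $\tau(X)$ be the number of ends of these demands in $X$, counted with multiplicity. We call $P\subseteq V(K)$ an \emph{outlet} if
\begin{equation}\label{eq:outlet}
\tau(X)\le16\,|\delta_K(X)|\qquad\text{for all }X\subseteq V(K)\setminus P .
\end{equation}

Suppose that the surface of $K$ is not the sphere and that a shortest non-contractible cycle $\Gamma$ of $K^*$ has length at least $20r$, for an integer $r\ge c$. Fix a vertex $b$ of $\Gamma$. Let $\Gamma_1$ be an arc of $\Gamma$ with $r$ edges that starts at $b$. Let $\Gamma_2$ be an arc with $r$ edges that starts at a vertex of $\Gamma$ farthest from $b$. All vertices of $\Gamma_2$ have distance at least $9r$ from $b$. For $j=1,2$ choose one end in $K$ of every edge of $\Gamma_j$. This gives a multiset $P_j$ of $r$ vertices of $K$.

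\begin{definition}
The pair $(K,M)$ is a \emph{planar piece} if $K$ is embedded in the sphere, $M$ comes with a routing in $K$ of congestion $4$, and there is an outlet $P$ with $|P|\le k$ that lies on one face.

It is a \emph{wide piece} if $K$ and $r$ are as in the preceding paragraph, $r/24\le k\le r$, and both $P_1$ and $P_2$ are outlets.
\end{definition}

\begin{lemma}\label{lem:pieces}
In polynomial time one can find a set $F$ of $O(\varphi)$ edges, and pieces whose graphs are distinct components of $G-F$, such that the total number of demands in the pieces is $\Omega(\varphi)$ and at most $4\varphi$.
\end{lemma}

\subsection{Planar pieces}\label{sec:planarpieces}

We first prove Lemma~\ref{lem:pieces} under the assumption that, after deleting $O(\varphi)$ edges, we have planar components carrying a multiflow of value $\Omega(\varphi)$. The argument follows \cite{CKS09}.

Theorem~\ref{thm:cks} gives a family $\mathcal Q$ of $\Omega(\varphi)$ paths with congestion $4$ in these components. Giving each path the value $\frac14$ shows $|\mathcal Q|\le4\varphi$. Let $\tau'(X)$ count the ends in $X$ of the paths currently in $\mathcal Q$. While $\mathcal Q\neq\emptyset$, let $C$ be the vertex set of a component of the current graph that contains a path of $\mathcal Q$. We maintain sets $\emptyset\ne P\subseteq X\subseteq C$ such that
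\begin{itemize}
\item $X$ and $(C\setminus X)\cup P$ induce connected subgraphs;
\item $\tau'(X)>0$ and $\tau'(X)\ge16|\delta(X)|$;
\item $P$ lies on one face of the subgraph induced by $X$, contains all ends of $\delta(X)$ in $X$, and has at most $\max\{1,|\delta(X)|\}$ vertices.
\end{itemize}
Initially $X=C$ and $P$ is a single vertex.

A minimum cut computation tells whether some $Y\subseteq X\setminus P$ has $\tau'(Y)>16|\delta(Y)|$. If so, we may take $Y$ connected. Let $O$ be the component of $C\setminus Y$ that contains $(C\setminus X)\cup P$. Replace $X$ by $X'=C\setminus O$, and $P$ by the set of ends of $\delta(X')$ in $X'$. The set $X'$ is connected, contains $Y$, and has $\delta(X')\subseteq\delta(Y)$. Since $O$ is connected, it lies in one face of the subgraph induced by $X'$. So the conditions are preserved, and $X$ has become smaller.

Suppose now that there is no such $Y$. At most $4|\delta(X)|\le\tau'(X)/4$ paths use an edge of $\delta(X)$. Hence the number $k$ of paths inside $X$ satisfies $k\ge\tau'(X)/4\ge4|\delta(X)|$. Their demands and the subgraph induced by $X$ form a planar piece with outlet $P$. We add $\delta(X)$ to $F$, remove $X$ from the graph, and remove all paths meeting $X$ from $\mathcal Q$. These are at most $2k$ paths.

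In the end at least half of the original paths belong to pieces, and at most $\varphi$ edges have been added to $F$.

\subsection{Wide pieces}

\begin{lemma}\label{lem:smallside}
Let $K,\Gamma,r,P_1,P_2$ be as above, and let $|\delta_K(X)|<r$. Then one of the sets $X$ and $V(K)\setminus X$, called the \emph{small side}, induces a planar graph and contains at most $|\delta_K(X)|$ elements of each multiset $P_j$.
\end{lemma}

\begin{proof}
Decompose $\delta_K(X)$ into edge-disjoint cycles $C_1,\dots,C_m$ of $K^*$. Each $C_i$ is contractible and bounds a disc. Let $Y_i$ be the set of vertices of $K$ in this disc, and let $Y$ be the symmetric difference of all $Y_i$. Then $\delta_K(Y)=\delta_K(X)$, so $Y$ is $X$ or its complement. A component of $K[Y]$ contains no edge of any $C_i$, so it lies in one of the discs. Thus $K[Y]$ is planar.

It remains to show that at most $|C_i|$ edges of $\Gamma$ lie in the closed disc of $C_i$. If $\Gamma$ misses $C_i$, it is outside the disc. Otherwise, as $\Gamma$ is isometric, all common vertices of $\Gamma$ and $C_i$ lie on an arc $A$ of $\Gamma$ that has at most $|C_i|$ edges and has its ends on $C_i$. The rest of $\Gamma$ is entirely inside or entirely outside the disc. If it were inside, we could replace it by an arc of $C_i$ and obtain a non-contractible closed walk of length at most $2|C_i|<|\Gamma|$. So it is outside.
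\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:pieces}]
By Section~\ref{sec:planarpieces} we may assume $g\ge1$. Let $w=\varphi/(4g)$. While the dual of some component has a non-contractible cycle of length at most $w$, delete the edges of that cycle. Cutting the surface along the cycle and capping the holes gives either one surface of smaller Euler genus, or two surfaces whose Euler genera are positive and add up to the old one. We give the new components their induced cellular embeddings. The sum of $2g'-1$ over all components embedded with Euler genus $g'\ge1$ decreases. So there are at most $2g$ steps, and we delete at most $\varphi/2$ edges.

The paths of $f$ that avoid these edges have total value at least $\varphi/2$. If the components on spheres carry value at least $\varphi/4$, Section~\ref{sec:planarpieces} applies. Otherwise one of the at most $g$ other components, $K$, carries value at least $w$. Let $f_d\le1$ be the value routed in $K$ for demand $d$. Put $r=\lfloor w/20\rfloor\ge c$ and define $\Gamma,P_1,P_2$ as above.

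Consider the following single-commodity flow problem in $K$. Each end of a demand $d$ may supply up to $f_d$, each element of $P_1$ may absorb one unit, and edges have capacity one. Let $\beta(X)$ be the total supply in $X$.

\smallskip
{\bf Case 1:} the maximum flow has value less than $r/2$. Then some $X\subseteq V(K)$ satisfies
\[
\beta(V(K)\setminus X)+|\delta_K(X)|+|P_1\cap X|<r/2 .
\]
The complement of $X$ is not the small side, since then $r=|P_1|\le|\delta_K(X)|+|P_1\cap X|$. Hence $K[X]$ is planar. It carries a multiflow of value at least $w-r/2=\Omega(\varphi)$. We delete $\delta_K(X)$ and apply Section~\ref{sec:planarpieces}.

\smallskip
{\bf Case 2:} there is a flow of value exactly $r/2$. Let $z_d\le f_d$ be the larger of the amounts supplied by the two ends of $d$. Then $r/4\le\sum_d z_d\le r/2$. Both ends of every $d$ can simultaneously send $z_d$ to $P_1$: one end uses its own flow, and the other first follows $f$ to that end. This puts at most $3$ units on each edge and delivers at most $2$ units to each element of $P_1$.

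Next, every $X\subseteq V(K)$ satisfies
\[
|P_1\cap X|-|P_2\cap X|=|P_2\setminus X|-|P_1\setminus X|\le|\delta_K(X)| .
\]
This is trivial if $|\delta_K(X)|\ge r$ and follows from Lemma~\ref{lem:smallside} otherwise. So there are $r$ edge-disjoint paths to $P_2$, one from each element of $P_1$. Continuing the flow along them adds at most $2$ units per edge. Hence, if both ends of $d$ have weight $z_d$, every set $X$ that misses $P_1$ or misses $P_2$ has weight at most $5|\delta_K(X)|$.

Apply Lemma~\ref{lem:group} in $K$ with $\Lambda=1$ to the demands with $z_d>0$, and let $M$ be the selected set. It has at least $r/24$ demands. It has at most $r$, because there are at most $r$ groups. Each group contains at most two ends of demands in $M$. If $X$ misses $P_1$ or $P_2$, then at most $5|\delta_K(X)|$ groups lie inside $X$, and at most $|\delta_K(X)|$ groups have a tree that meets $\delta_K(X)$. Thus $\tau(X)\le12|\delta_K(X)|$, and $(K,M)$ is a wide piece.
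\end{proof}

\section{Splitting a piece into even subgraphs (Step 3)}\label{sec:split}

\subsection{Disjoint cuts in triangle-free graphs}

In the square grid, take every sixth horizontal cut and every sixth vertical cut. Deleting them leaves components of bounded size, and the six shifted copies of this system are edge-disjoint. The next lemma finds such systems in every triangle-free graph of bounded genus. The rounding of a sum and a difference in its proof is the device known from two-commodity flows \cite{Hu63,RW66}.

\begin{lemma}\label{lem:cuts}
For every $g$ there is an integer $\rho\ge1$ with the following property. In a triangle-free graph $J$ of Euler genus at most $g$, one can find in polynomial time vertex sets $U_i^j$ ($i=1,\dots,6$; $j=1,2$) such that
\begin{enumerate}
\item[(i)] the twelve cuts $\delta_J(U_i^j)$ are pairwise disjoint;
\item[(ii)] for each $i$, every component of $J-\delta_J(U_i^1)-\delta_J(U_i^2)$ has weak diameter at most $\rho$ in $J$.
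\end{enumerate}
\end{lemma}

\begin{proof}
Let $\ell$ be as in Theorem~\ref{thm:dn} and put $R=6\ell+6$. Apply Theorem~\ref{thm:asdim} with $s=22R+1$ to obtain $A_1,A_2,A_3$ and $\rho_0$. Let $\rho=\lceil\rho_0\rceil+22R$. For $j=1,2$ let $d_j(x)=\min\{\dist_J(x,A_j),12R\}$.

Every connected subgraph on which $d_j\le11R$ has weak diameter at most $\rho$. To see this, move each of its vertices to a nearest vertex of $A_j$; adjacent vertices end up at distance at most $s$.

We look for sets satisfying
\begin{align}
\{x:d_j(x)\le(2i-2)R\}\ \subseteq\ U_i^j\ \subseteq\ \{x:d_j(x)<(2i-1)R\}&\qquad\text{for all }i,j,\label{eq:sandwich}\\
\delta_J(U_i^1)\cap\delta_J(U_{i'}^2)=\emptyset&\qquad\text{for all }i,i'.\label{eq:disjoint}
\end{align}
These conditions imply the lemma. By \eqref{eq:sandwich}, both ends of an edge in $\delta_J(U_i^j)$ have $d_j\le(2i-1)R$, so they lie in $U_{i'}^j$ for all $i'>i$. With \eqref{eq:disjoint} this gives (i). A component in (ii) lies inside $U_i^1$, inside $U_i^2$, or outside both. In the first two cases $d_1$ or $d_2$ is at most $11R$ on it. In the last case it is a connected subset of $A_3$. This gives (ii).

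\smallskip
{\bf Existence.} Take a coloring $\chi:V(J)\to\{0,1\}$ as in Theorem~\ref{thm:dn}. For a monochromatic component $Q$ define
\[
p_j(Q)=\frac1{2\ell+2}\,\min_{x\in Q}d_j(x)\qquad(j=1,2).
\]
For adjacent components the minima differ by at most $\ell+1$. Hence $p_1+p_2$ and $p_1-p_2$ each differ by at most $1$ between adjacent components. For both choices of sign, let $h^{\pm}(Q)$ be the unique integer congruent to $\chi(Q)$ modulo $2$ in the interval
\[
\bigl(\,p_1(Q)\pm p_2(Q)-1,\ p_1(Q)\pm p_2(Q)+1\,\bigr].
\]
Adjacent components have different colors. So between them $h^+$ changes by an odd number of absolute value less than $3$, that is, by $\pm1$. The same holds for $h^-$.

Put $q_1=(h^++h^-)/2$ and $q_2=(h^+-h^-)/2$, and regard these as functions on $V(J)$. Along any edge at most one of them changes. Also $|q_j-p_j|\le1$, which implies $|(2\ell+2)q_j(x)-d_j(x)|\le3\ell+2$ for every vertex $x$. Therefore the sets
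\[
U_i^j=\{x:(2\ell+2)\,q_j(x)\le(2i-2)R+3\ell+2\}
\]
satisfy \eqref{eq:sandwich} and \eqref{eq:disjoint}.

\smallskip
{\bf Algorithm.} We do not need to compute $\chi$. Label each vertex with the twelve bits that record its membership in the sets. Then \eqref{eq:sandwich} restricts the label of each vertex, and \eqref{eq:disjoint} restricts the pair of labels on each edge. Given \eqref{eq:sandwich}, only edges of the subgraph induced by $\{x:d_1(x)\le11R\}$ can violate \eqref{eq:disjoint}. Each component of this subgraph lies in a ball of radius $\rho$ in $J$, so it has bounded treewidth \cite{Epp00}. Dynamic programming finds a feasible labeling of it, and we have just shown that one exists. All other vertices receive any label allowed by \eqref{eq:sandwich}.
\end{proof}

We now fix $c=2\rho+1$.

\subsection{Even subgraphs that preserve terminal cuts}

Let $(K,M)$ be a piece, and let $S'$ consist of $S$ and the ends of the edges in $F$. Let $T$ consist of $S'\cap V(K)$, the ends of the demands in $M$, and the outlet $P$ or the outlets $P_1,P_2$. Then
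\begin{equation}\label{eq:T}
|T|\le50k+|S'\cap V(K)| .
\end{equation}
Let $Z$ be the set of edges that lie in some bond of $K$ that has at most $c$ edges and separates $T$. It can be computed by enumeration.

In both kinds of pieces, every cycle of $K^*$ of length at most $c$ is contractible, and hence a bond of $K$. By Fact~\ref{fact:defect}, every 3-bond of $K$ separates $T$. So \emph{all edges of triangles of $K^*$ belong to $Z$}. This is the only place where we use that $S$ is a defect set.

\begin{lemma}\label{lem:split}
In polynomial time one can construct even graphs $K_1,\dots,K_6$ on $V(K)$, consisting of copies of edges of $K$, such that the following holds.
\begin{enumerate}
\item[(a)] An edge outside $Z$ has at most one copy in $K_1,\dots,K_6$ together. An edge in $Z$ has between two and four copies in each $K_i$.
\item[(b)] Delete from $K^*$ all edges that have a copy in $K_i$, and call the resulting components the \emph{cells} of $K_i$. Every cell has weak diameter at most $\rho$ in $K^*$.
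\item[(c)] For every $i$ and every $X\subseteq V(K)$ there is a set $X'\subseteq V(K)$ with $X'\cap T=X\cap T$ and $|\delta_K(X')|\le c\,|\delta_{K_i}(X)|$.
\end{enumerate}
\end{lemma}

\begin{proof}
The graph $J=K^*-Z$ is triangle-free. Apply Lemma~\ref{lem:cuts} to $J$. Let $K_i$ be the disjoint union of $\delta_{K^*}(U_i^1)$, $\delta_{K^*}(U_i^2)$ and two copies of $Z$. Cuts of $K^*$ are even subgraphs of $K$, so $K_i$ is even. Properties (a) and (b) follow from (i) and (ii).

For (c), we add edge sets of $K$ modulo $2$. In each cell of $K_i$ choose a root, and fix a shortest-path tree of $K^*$ from that root. For a dual vertex $x$, let $R_x$ be the path to $x$ in the tree belonging to its cell. It has at most $\rho$ edges. For an edge $e$ with dual ends $x,y$ put
\[
W_e=R_x+\{e\}+R_y .
\]
This set has at most $c$ edges.

Suppose that $e$ has no copy in $K_i$. Then $x$ and $y$ lie in the same cell, so $R_x$ and $R_y$ belong to the same tree. Thus $W_e$ is empty or is a cycle of $K^*$ through $e$. In the second case it is a bond of $K$, and it does not separate $T$ because $e\notin Z$. In both cases $W_e=\delta_K(Y_e)$ for a set $Y_e$ with $Y_e\cap T=\emptyset$.

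The cut $\delta_K(X)$ is an even subgraph of $K^*$. So the paths $R_x$ cancel in the following sum:
\[
\delta_K(X)=\sum_{e\in\delta_K(X)}W_e .
\]
Let $X'$ be the symmetric difference of $X$ and of all $Y_e$ for which $e\in\delta_K(X)$ has no copy in $K_i$. Then $X'\cap T=X\cap T$. Moreover, $\delta_K(X')$ is the sum of the sets $W_e$ over the remaining edges of $\delta_K(X)$, and there are at most $|\delta_{K_i}(X)|$ of these.
\end{proof}

Since $K$ is connected, (c) shows that $T$ lies in a single component of each $K_i$.

Call a family of paths in $K$ \emph{admissible} if they serve distinct demands of $M$, have congestion $24$, and share no edge outside $Z$. Suppose that some demands of $M$ have connected subgraphs containing their ends, and that these are edge-disjoint in the graph $K_1+\dots+K_6$, where all copies are kept distinct. Then, by (a), choosing a path in each subgraph gives an admissible family.

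\subsection{Leading the terminals to an outlet}\label{sec:lead}

Put $\Lambda=16c$. In Steps 4 and 5 we want an admissible family of size $\Omega(k)$. If $2k<\Lambda$, one path suffices, so assume $2k\ge\Lambda$. Apply Lemma~\ref{lem:group} in $K_1$ with all weights equal to one. We obtain groups of at least $\Lambda$ ends each, edge-disjoint trees in $K_1$, and a set $M'\subseteq M$ with $|M'|\ge k/(6\Lambda)$. No group is used by two demands of $M'$.

\begin{lemma}\label{lem:escape}
For every outlet $P\subseteq T$ and every $i$, one can find edge-disjoint paths in $K_i$, one from each group to $P$.
\end{lemma}

\begin{proof}
If $X$ misses $P$, then so does the set $X'$ from Lemma~\ref{lem:split}(c). By \eqref{eq:outlet},
\[
\tau(X)=\tau(X')\le16|\delta_K(X')|\le\Lambda|\delta_{K_i}(X)| .
\]
So all ends can simultaneously send $1/\Lambda$ units of flow to $P$ in $K_i$, with unit edge capacities. Add one source for each group, with arcs to the ends in that group. Every source can then send one unit. An integral flow with these supplies gives the paths.
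\end{proof}

\section{Planar pieces: routing through a face (Step 4)}\label{sec:planar}

We need to thin out a set of demands on a face so that all cuts shrink simultaneously. The sweep in the next proof is the one used for coloring points with respect to bottomless rectangles; compare \cite{ACC13}.

\begin{lemma}\label{lem:chords}
Let $m$ chords of a circle with distinct ends and an integer $t\ge1$ be given. For an arc $I$, let $n(I)$ be the number of chords with exactly one end in $I$. In polynomial time one can select at least $m/(2t+1)^2$ chords such that, for every arc $I$, at most $2+n(I)/t$ selected chords have exactly one end in $I$.
\end{lemma}

\begin{proof}
Cut the circle open, so that each chord has a left and a right end. Passing to complements, we need only consider intervals $I$.

Process the chords in the order of their left ends, and keep the processed chords in a list sorted by their right ends. Give each new chord one of $2t+1$ colors, different from those of its $t$ predecessors and its $t$ successors in the list. Then at every moment, two chords of the same color have at least $t$ chords between them in the list.

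Consider the chords that start to the left of $I$ and end in $I$. They are consecutive in the list at the moment when the sweep reaches $I$. So if there are $n_1$ of them, at most $1+n_1/t$ have any given color. A second coloring, made symmetrically from right to left, does the same for the chords that start in $I$ and end to its right. Select the chords with the most frequent pair of colors.
\end{proof}

\begin{lemma}\label{lem:planarroute}
In a planar piece one can find an admissible family of $\Omega(k)$ paths in polynomial time.
\end{lemma}

\begin{proof}
Take the groups, the trees in $K_1$ and the set $M'$ from Section~\ref{sec:lead}. By Lemma~\ref{lem:escape}, each group has a path in $K_2$ to a vertex of $P$, which we call its \emph{exit}. The \emph{chord} of a demand in $M'$ joins the exits of the groups of its two ends. These exits may coincide.

If they do not, they are connected by a walk in $K$ that uses two paths in $K_2$, two trees in $K_1$, and the given path of the demand. Each of these three kinds contributes at most $4$ to the load of an edge of $K$. By Lemma~\ref{lem:split}(c), for every $X\subseteq V(K)$,
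\begin{equation}\label{eq:chords}
\text{at most }12c\,|\delta_{K_3}(X)|\text{ chords have exactly one end in }X .
\end{equation}

Order $P$ cyclically along its face, using one occurrence of each vertex. Order the ends of the chords accordingly, breaking ties arbitrarily. Apply Lemma~\ref{lem:chords} with $t=48c$. This selects $\Omega(k)$ chords.

Let $K'$ be the component of $K_3+K_4+K_5+K_6$ that contains $T$. It is an even plane graph with $P$ on one face. Let $H'$ contain two copies of every selected chord whose ends are different vertices. Then $K'+H'$ is even.

We check the cut condition for a bond $\delta_{K'}(X)$ with $\delta_{H'}(X)\ne\emptyset$. This bond separates $T$. Each of $K_3,\dots,K_6$ connects $T$ and is even, so $|\delta_{K'}(X)|\ge8$. Both sides of the bond are connected in $K$, so by planarity $X\cap P$ is an arc of the cyclic order. By Lemma~\ref{lem:chords} and \eqref{eq:chords},
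\[
|\delta_{H'}(X)|\le2\Bigl(2+\frac{12c\,|\delta_{K'}(X)|}{48c}\Bigr)=4+\tfrac12|\delta_{K'}(X)|\le|\delta_{K'}(X)| .
\]
Theorem~\ref{thm:os} gives edge-disjoint paths in $K'$ for the selected chords. For each selected demand, combine the path of its chord with the trees and the $K_2$-paths of its groups. These connected subgraphs are edge-disjoint in $K_1+\dots+K_6$.
\end{proof}

\section{Wide pieces: routing along closed walks (Step 5)}\label{sec:wide}

\begin{lemma}\label{lem:lanes}
In a wide piece one can find in polynomial time $\lfloor r/c\rfloor$ edge-disjoint connected subgraphs of $K_4$, each of which shares a vertex with every path from $P_1$ to $P_2$ in $K$.
\end{lemma}

\begin{proof}
Let $B$ be the subgraph of $K^*$ induced by the vertices at distance at most $3r$ from $b$. Its fundamental group is generated by closed walks of length at most $6r+1<|\Gamma|$. So every closed walk in $B$ is contractible on the surface.

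Choose a root in each cell of $K_4$. For a dual vertex $x$, let $\psi(x)$ be the distance from $b$ to the root of the cell of $x$. Then $|\psi(x)-\dist_{K^*}(b,x)|\le\rho$. Hence $\psi$ changes by at most $c$ along any edge, and it changes only along edges that have a copy in $K_4$.

For $j=1,\dots,\lfloor r/c\rfloor$, the set $\{x:\psi(x)\le r+jc\}$ contains $\Gamma_1$ and lies in $B$. Let $W_j$ be the component containing $\Gamma_1$ of the subgraph that this set induces. The cuts $\delta_{K^*}(W_j)$ are pairwise disjoint and consist of edges of $K_4$. We find the $j$-th subgraph within $\delta_{K^*}(W_j)$.

Let $N$ be a thin closed neighborhood of $W_j$ in the surface. Every closed curve in $N$ is contractible, so every boundary curve of $N$ bounds a disc. One of these discs, $\Delta$, contains $N$. Otherwise the surface would consist of $N$ with discs attached, and would be simply connected, which it is not.

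Let $\gamma$ be the boundary of $\Delta$. It meets $K^*$ only by crossing edges of $\delta_{K^*}(W_j)$. The faces of $K^*$ that it visits and the edges that it crosses form a closed walk $L_j$ in $K$. The subgraph traversed by $L_j$ is our $j$-th subgraph.

We claim that $\Gamma_2$ is outside $\Delta$. Let $A$ be the arc of $\Gamma$ that contains $\Gamma_2$ and has its ends, but no other vertex, in $W_j$. Since $\Gamma$ is isometric, the complementary arc $A'$ lies in $B$. Let $A''$ be a path in $W_j$ with the same ends. The closed walk formed by $A'$ and $A''$ lies in $B$ and is contractible. As $\Gamma$ is not, the closed walk formed by $A$ and $A''$ is non-contractible. Hence $A\not\subseteq\Delta$. The part of $A$ outside $N$ is connected, avoids $\gamma$, and contains $\Gamma_2$. This proves the claim.

Now let $Q$ be a path in $K$ from $P_1$ to $P_2$. Extend it by half an edge at each end to a curve from $\Gamma_1$ to $\Gamma_2$. This curve starts in the interior of $\Delta$ and ends outside $\Delta$, so it meets $\gamma$. Therefore $\gamma$ visits a face of $K^*$ that corresponds to a vertex of $Q$, and this vertex lies on $L_j$.
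\end{proof}

\begin{lemma}\label{lem:wideroute}
In a wide piece one can find an admissible family of $\Omega(k)$ paths in polynomial time.
\end{lemma}

\begin{proof}
Take the groups, the trees in $K_1$ and the set $M'$ from Section~\ref{sec:lead}. By Lemma~\ref{lem:escape}, each group has a path to $P_1$ in $K_2$ and a path to $P_2$ in $K_3$. The union of its tree and these two paths is connected and contains a path from $P_1$ to $P_2$. So it meets every subgraph from Lemma~\ref{lem:lanes}.

Choose $\min\{|M'|,\lfloor r/c\rfloor\}$ demands of $M'$. This number is $\Omega(k)$, since $r\ge\max\{k,c\}$. Give each of them its own subgraph from Lemma~\ref{lem:lanes}, together with the trees and paths of its groups. The resulting subgraphs are connected and are edge-disjoint in $K_1+\dots+K_4$.
\end{proof}

\section{Removing the remaining conflicts (Step 6)}\label{sec:conflicts}

The set $Z$ can be much larger than $T$, because small bonds can occur in long series. However, only a few paths can enter such a series. The next lemma holds in all graphs. Its induction resembles the treewidth reduction of Marx, O'Sullivan and Razgon \cite{MOR13}.

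Given a graph and a vertex set $T$, a \emph{block} is either a single edge, or the set of edges with both ends in $X$, for some $X$ with $X\cap T=\emptyset$ and $|\delta(X)|\le2c$.

\begin{lemma}\label{lem:blocks}
For each $m=0,\dots,c$ there is a constant $a_m$ with the following property. In any graph $K$ with a vertex set $T$, the edges of all bonds of size at most $m$ that separate $T$ can be covered by at most $a_m|T|$ blocks.
\end{lemma}

\begin{proof}
We use induction on $m$, with $a_0=0$. By treating the components separately, we may assume that $K$ is connected and $|T|\ge2$. Call a bond \emph{thin} if it has size at most $m$ and separates $T$.

Consider partitions of $V(K)$ into nonempty parts that are indexed by the nodes of a tree and have two properties. Every edge of $K$ lies inside a part or joins adjacent parts, and the edges between any two adjacent parts form a thin bond. Choose such a partition with as many parts as possible.

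No thin bond $\delta(X)$ has all its edges inside one part $Q$. Indeed, the union of the parts in any branch of the tree at $Q$ is a side of a bond, so it is connected. It would be incident to no edge of $\delta(X)$. So it would lie, together with its neighbors in $Q$, on one side of $\delta(X)$. We could then split $Q$ into $Q\cap X$ and $Q\setminus X$.

Mark the parts that meet $T$ or have degree at least three in the tree. Every leaf meets $T$, so at most $2|T|$ parts are marked. The unmarked parts form at most $2|T|$ maximal paths in the tree. The union of the parts along such a path misses $T$ and has at most $2m$ leaving edges, so it defines a block. Let $F_0$ be the set of edges leaving marked parts. Then $|F_0|\le4m|T|$, and we take each of these edges as a block. Let $T'$ consist of $T$ and the ends of $F_0$, so $|T'|\le9m|T|$.

Let $e$ be an edge of a thin bond $B$ that is not yet covered. It lies inside a marked part, and so does its component $K'$ of $K-F_0$. Thus $B\cap E(K')$ is a proper subset of $B$. It is a cut of $K'$, so it contains a bond $B'$ of $K'$ through $e$, and $|B'|\le m-1$. Both sides of $B'$ contain an end of an edge in $F_0$, since otherwise $B'$ would be a cut of $K$ properly contained in $B$. So $B'$ separates $T'$.

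By induction, all these edges $e$ are covered by $a_{m-1}|T'|$ blocks for $K-F_0$ and $T'$. A set that misses $T'$ has the same leaving edges in $K$ as in $K-F_0$, so these are also blocks for $K$ and $T$. We can take $a_m=2+4m+9m\,a_{m-1}$.
\end{proof}

\begin{lemma}\label{lem:conflicts}
In an admissible family, $O(|T|)$ pairs of paths share an edge.
\end{lemma}

\begin{proof}
Shared edges belong to $Z$, which is covered by $a_c|T|$ blocks. All paths have their ends in $T$. So a path that uses an edge inside a set $X$ with $X\cap T=\emptyset$ also uses an edge of $\delta_K(X)$. Hence every block is used by at most $24\cdot2c$ paths, and the number of pairs is at most $(48c)^2a_c|T|$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

Take the pieces from Lemma~\ref{lem:pieces}, and in each of them the admissible family from Lemma~\ref{lem:planarroute} or Lemma~\ref{lem:wideroute}. Together these are $p$ paths for distinct demands, where $p=\Omega(\varphi)$ and $p\le4\varphi$.

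Form the graph on these paths in which two paths are adjacent if they share an edge, and let $q$ be its number of edges. The pieces are vertex-disjoint, and $|S'|\le|S|+2|F|$. So Lemma~\ref{lem:conflicts} and \eqref{eq:T} give $q=O(\varphi+|S|)$. By Tur\'an's theorem there is an independent set of size at least
\[
\frac{p^2}{p+2q}=\Omega\Bigl(\frac{\varphi^2}{\varphi+|S|}\Bigr),
\]
and the minimum-degree greedy algorithm finds one. Its paths are edge-disjoint and serve distinct unit demands. They give an integral multiflow in the original instance. Every step runs in polynomial time for fixed $g$.

For the second bound, note that we route at least one path. This suffices if $\varphi\le\sqrt{|S|}$. Otherwise $\varphi^2/(\varphi+|S|)\ge\varphi/(1+\sqrt{|S|})$. \qed

\paragraph{Tightness.}
The planar instance of Garg, Vazirani and Yannakakis \cite{GVY97} has $k$ demands, $\Theta(k^2)$ vertices, of which $\Theta(k^2)$ have odd degree, and a multiflow of value $k/2$. No two of its demands can be routed on edge-disjoint paths. Let $S$ be the set of vertices of odd degree. Then the integrality gap is $\Omega(\sqrt{|S|})$. For $t$ disjoint copies we have $\varphi=\Theta(tk)$ and $|S|=\Theta(tk^2)$, while the integral optimum is $t=\Theta\bigl(\varphi^2/(\varphi+|S|)\bigr)$. So the first bound has the right order throughout the range $\varphi\le|S|\le\varphi^2$.

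\section{Proofs of Corollaries~\ref{cor:euler} and~\ref{cor:tree}}

The first statement of Corollary~\ref{cor:euler} is Theorem~\ref{thm:main} with $S=\emptyset$. For the second, Tardos and Vazirani \cite{TV93} showed that the minimum capacity of a multicut is $O(\gamma^3)\cdot\varphi$ if $G$ has no $K_{\gamma,\gamma}$ minor. Graphs of Euler genus at most $g$ have no such minor for some $\gamma$ depending only on $g$. Finite demand capacities can be modeled by pendant supply edges, which do not affect the genus.

For Corollary~\ref{cor:tree}, let $O$ be the set of vertices of odd degree. Raise by one the capacity of every tree edge whose removal splits the tree into two parts with an odd number of vertices of $O$ each. Now all degrees are even, and the LP value has not decreased. Apply Corollary~\ref{cor:euler}. \qed

\end{document}
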